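\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MC}{\mathrm{MC}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\bis}{\mathrm{bis}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\bG}{\bm{G}}
\newcommand{\bA}{\bm{A}}
\newcommand{\bW}{\bm{W}}
\newcommand{\bg}{\bm{g}}
\newcommand{\ba}{\bm{a}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sG}{\mathcal{G}}

\title{Beating the Spectral Bound on Near-Ramanujan Graphs is NP-Hard}
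\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The maximum cut of a random $d$-regular graph contains a fraction $\frac12+\frac{P_*+o(1)}{\sqrt d}$ of the edges, where $P_*\approx0.763$ is Parisi's constant. The smallest eigenvalue certifies only $\frac12+\frac{1}{\sqrt d}$. Bandeira, Banks, Kunisky, Moore, and Wein argued, from a new average-case conjecture, that no efficient certificate does better.

We show that this entire gap is NP-hard on graphs that share the spectral bound and the local structure of a random graph. Given a near-Ramanujan graph of large girth and degree $d\le n^{\eps}$, it is NP-hard under randomized reductions to decide whether its maximum cut essentially meets the spectral bound or essentially equals the Parisi value. The same holds for minimum bisection. For constant $d$ we prove the analogous statement for maximum $k$-cut, for every $k$, on graphs with nontrivial spectrum in $[-2\sqrt{d-1}-\eps,\,O(\sqrt d)]$. Under the Unique Games Conjecture, we also show that Hoffman's bound for near-colorability cannot be improved by more than one color on graphs of large girth with smallest eigenvalue at least $-2\sqrt{d-1}-\eps$.

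The reductions plant a worst-case subspace at the edge of the spectrum of a random lift. If the input formula is unsatisfiable, every vector in this subspace looks like a mixture of Gaussians. We prove from the Parisi equation that such eigenvectors do not change the ground state energy. Our hard instances are not uniformly random graphs, and the average-case conjecture remains open.
\end{abstract}

\section{Introduction}

Several optimization problems on random graphs have an optimum that is known precisely and yet seems impossible to certify efficiently. The evidence for this comes from lower bounds against particular classes of algorithms, or from conjectures about planted models. In this paper we ask how much of the phenomenon, with its sharp constants, can be derived from worst-case complexity.

\paragraph{The certification gap.}
Let $\MC_k(G)$ be the largest fraction of edges of $G$ that can be cut by a partition into $k$ parts. For a uniformly random $d$-regular graph $\bG\sim\sG_{n,d}$, as $n\to\infty$ and then $d\to\infty$,
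\begin{equation}\label{eq:true}
\MC_k(\bG)=\frac{k-1}{k}\Big(1+\frac{P_k+o_d(1)}{\sqrt d}\Big),
\end{equation}
where $P_k$ is the ground state energy of a spin glass and $P_2=2P_*\approx1.526$ \cite{DMS17,Sen18}. Hoffman's eigenvalue bound \cite{Hof70}, together with Friedman's theorem \cite{Fri08}, certifies the upper bound obtained by replacing $P_k$ with $2$. For coloring the gap is much wider. The chromatic number has order $d/\log d$, while Hoffman's bound certifies about $\sqrt d/2$.

Bandeira, Banks, Kunisky, Moore, and Wein \cite{BBKMW21} proposed that the spectral constants are optimal for large $d$. They plant a cut as an exact eigenvector, so that it creates no outlier in the spectrum, and they conjecture that a noisy version of this planted model cannot be distinguished from $\sG_{n,d}$. They note that deriving conjectures of this type from an assumption like $\mathsf P\ne\mathsf{NP}$ appears out of reach.

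\paragraph{The gap is NP-hard.}
Suppose we keep three features of the random graph: it is nearly Ramanujan, it is locally a tree, and its maximum cut is given by \eqref{eq:true}. Our main result, Theorem~\ref{thm:ram}, says that graphs with these three features are NP-hard to distinguish from graphs with the first two whose maximum cut meets the spectral bound. Thus any certifier that improves on the eigenvalue for $\sG_{n,d}$ must use some further property of that distribution, even if it improves the constant $2$ only to $1.99$.

The degree in Theorem~\ref{thm:ram} is an arbitrarily small power of $n$. Theorems~\ref{thm:cut} and~\ref{thm:col} treat constant degree, for $k$-cuts and for colorings. There the lower end of the spectrum, which is the end Hoffman's bound uses, obeys the same bound as in a random graph.

\paragraph{Planting a formula in the spectrum.}
From a formula we build a subspace of $\RR^N$. If the formula is satisfiable, the subspace contains a $\pm1$ vector. If not, the entries of every vector in it are distributed like a mixture of centered Gaussians. We make this subspace an eigenspace of a Ramanujan multigraph $H$, with eigenvalue about $-2\sqrt d$, and output a random lift of $H$. The output is an equitable block model with $N$ groups. In the satisfiable case it contains a cut that is an eigenvector, as in \cite{BBKMW21}.

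\paragraph{Why does the optimum not move?}
In the unsatisfiable case the planted eigenvectors are still present, and a cut can have large correlation with them. We must show that this gains nothing over \eqref{eq:true}. Intuitively, a random matrix already has Gaussian eigenvectors at the edge of its spectrum, so a few more should be harmless. Our eigenvectors, however, are only mixtures of Gaussians, and they may be concentrated on a small set of coordinates. Proposition~\ref{prop:edge} handles this. A concavity property of the Parisi equation shows that a mixture is no more useful than a single Gaussian. A stochastic control argument then shows that the energy gained along a Gaussian eigenvector is paid for in the orthogonal directions.

\paragraph{What is not proved.}
We do not prove hardness for $\sG_{n,d}$ itself. Section~\ref{sec:limits} explains why a reduction of our kind is unlikely to do so, and lists the other ways in which our results fall short.

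\subsection{Related Work}

\paragraph{Evidence on random instances.}
Planting an eigenspace to obstruct certification was introduced for the Sherrington--Kirkpatrick (SK) model in \cite{BKW20}. Kunisky and Yu \cite{KY24} extended the conjecture of \cite{BBKMW21} to random lifts of any fixed Ramanujan graph, and Yu \cite{Yu26} proved lower bounds against polynomial threshold functions for that problem. We take the use of lifts from \cite{KY24}, but our base graph is large and encodes a formula. Sum-of-squares lower bounds for cuts and for the SK model appear in \cite{MS16,MRX20,GJJPR20}.

\paragraph{Hardness of approximation.}
The literature on Max-Cut concentrates on the approximation ratio; see \cite{KKMO07} and the recent works \cite{OAI26,BGH26}. Penalizing the nonlinear part of a long code, as we do in Section~\ref{sec:cut}, is an idea of Khot and O'Donnell \cite{KO09}. The subspace in Section~\ref{sec:subspace} and its decoding are adapted from \cite{GRSW16,BRS17}. Our coloring reduction follows the pattern of \cite{DMR09}, with random sparsification as in \cite{AKS11}. For sampling from Ising models, a hardness result based on quiet planting \cite{Kun24} was later turned into NP-hardness under a spectral constraint \cite{GKK24}. We know of no earlier hardness result in which both the spectral bound and the optimum of the negative instances are those of a random graph.

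\subsection{Notation}

For functions $x,y$ from a finite set $V$ to a Euclidean space we use the \emph{normalized} inner product $\la x,y\ra=\frac1{|V|}\sum_u x_u\cdot y_u$, and $\|x\|^2=\la x,x\ra$. The \emph{law} of $x$ is the distribution of $x_u$ for uniform $u$. A multigraph is given by a symmetric nonnegative integer matrix with even diagonal. If it is regular, its \emph{nontrivial} eigenvalues are those on $\one^\perp$. The matrix $\bW$ is an $n\times n$ GOE matrix with off-diagonal variance $1/n$, and $\bg$ is a standard Gaussian variable. We abbreviate ``with probability $1-o(1)$'' to w.h.p.

\section{Main Results}

\subsection{Setup and Definitions}

Let $s_1,\dots,s_k\in\RR^{k-1}$ be unit vectors with $s_i\cdot s_j=-1/(k-1)$ for $i\neq j$. A \emph{$k$-coloring} is any map $x:V\to\{s_1,\dots,s_k\}$. It is \emph{balanced} if its classes have equal size. For a $d$-regular multigraph $G$ with adjacency matrix $A$, define
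\[
\val_k(G)=\max_{k\text{-colorings }x}\frac{-\la x,Ax\ra}{\sqrt d},
\qquad
\bis(G)=\max_{\text{balanced }x\in\{\pm1\}^V}\frac{\la x,Ax\ra}{\sqrt d}.
\]
Then $\MC_k(G)=\frac{k-1}{k}(1+\val_k(G)/\sqrt d)$, and the minimum bisection cuts a fraction $\frac12(1-\bis(G)/\sqrt d)$ of the edges. Hoffman's bound is $\val_k(G)\le-\lambda_{\min}(A)/\sqrt d$. The constant in \eqref{eq:true} is
\[
P_k=\lim_{n\to\infty}\EE\max_{\text{balanced }k\text{-colorings }x}\la x,\bW x\ra .
\]
For $k=2$ the balance constraint does not affect the limit, and $\bis(\bG)=P_2+o_d(1)$ w.h.p.\ for $\bG\sim\sG_{n,d}$ \cite{DMS17}.

We call a promise problem \emph{NP-hard} if a randomized polynomial-time algorithm maps satisfiable 3-CNF formulas to \textsc{yes} instances w.h.p., and unsatisfiable ones to \textsc{no} instances w.h.p. Such a problem has no efficient algorithm unless $\mathsf{NP}\subseteq\mathsf{BPP}$.

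\subsection{Near-Ramanujan Graphs}

\begin{theorem}\label{thm:ram}
Fix $\eps\in(0,0.1)$. Consider $d$-regular graphs $G$ on $n$ vertices with $1/\eps\le d\le n^\eps$, girth at least $1/\eps$, and all nontrivial eigenvalues at most $(2+\eps)\sqrt d$ in absolute value. On these graphs it is NP-hard to distinguish
\[
\textsc{yes}:\ \val_2(G)\ge2-\eps\qquad\text{from}\qquad\textsc{no}:\ |\val_2(G)-P_2|\le\eps .
\]
The same holds with $\bis$ in place of $\val_2$.
\end{theorem}

\begin{corollary}
Assume $\mathsf{NP}\not\subseteq\mathsf{BPP}$. Let $\mathcal A$ be a polynomial-time algorithm with $\mathcal A(G)\ge\val_2(G)$ for every regular graph $G$. Then infinitely many graphs in the class above satisfy $\val_2(G)\le P_2+\eps$ and $\mathcal A(G)\ge2-\eps$.
\end{corollary}

\noindent Indeed, otherwise thresholding $\mathcal A$ would solve the problem of Theorem~\ref{thm:ram}.

\subsection{Graphs of Constant Degree}

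\begin{theorem}\label{thm:cut}
For every $k\ge2$ and $\eps>0$ there are $C$ and $d_0$ such that the following holds for each fixed $d\ge d_0$. On $d$-regular graphs with girth at least $1/\eps$ and nontrivial eigenvalues in $[-2\sqrt{d-1}-\eps,\;C\sqrt d]$, it is NP-hard to distinguish
\[
\textsc{yes}:\ \val_k(G)\ge2-\eps\qquad\text{from}\qquad\textsc{no}:\ |\val_k(G)-P_k|\le\eps .
\]
\end{theorem}

\begin{theorem}\label{thm:col}
Assume the Unique Games Conjecture. There are absolute constants $C$ and $d_0$ such that the following holds for each fixed $d\ge d_0$ and $\eps>0$, with
\[
k=1+\left\lceil \frac{d}{\lfloor2\sqrt{d-1}\rfloor}\right\rceil .
\]
On $d$-regular $n$-vertex graphs with girth at least $1/\eps$ and $\lambda_{\min}\ge-2\sqrt{d-1}-\eps$, it is NP-hard to distinguish
\[
\textsc{yes}:\ \MC_k(G)\ge1-\eps\qquad\text{from}\qquad\textsc{no}:\ \text{every independent set has size at most }\frac{Cn\log d}{d}.
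\]
\end{theorem}

In the \textsc{no} case the chromatic number is $\Omega(d/\log d)$, the same order as for $\sG_{n,d}$. For small $\eps$, Hoffman's bound shows that $\MC_{k-2}(G)<1-\eps$ for every graph in the class. So the value of $k$ is within one of the best possible.

\subsection{Discussion of Limitations}\label{sec:limits}

\paragraph{The instances are not uniformly random.}
There is a standard obstruction to making them so, in the spirit of \cite{FF93}. Fix a large $d$. Suppose a reduction always maps satisfiable formulas to graphs with $\val_2\ge1.9$. Suppose also that its output on an unsatisfiable formula can be coupled with $\bG\sim\sG_{n,d}$ so that, with probability $0.9$, the two differ in at most $n\sqrt d/100$ edges. Let Arthur sample $\bG$ and ask Merlin for coins on which the reduction outputs a graph this close to $\bG$. If the formula is satisfiable, such coins exist only when $\val_2(\bG)\ge1.8$, which has probability $o(1)$. We would get $\mathsf{coNP}\subseteq\mathsf{AM}$.

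\paragraph{The top of the spectrum at constant degree.}
We do not know whether Theorem~\ref{thm:ram} holds for constant $d$. The reduction in Theorem~\ref{thm:cut} is built from local gadgets, and these create small dense subgraphs and hence positive outliers. Theorem~\ref{thm:col} makes no claim about the second eigenvalue. It also depends on the Unique Games Conjecture, and its constant $C$ is not sharp.

\section{Reduction from Satisfiability to a Subspace Problem}\label{sec:subspace}

\begin{definition}
A vector $f\in\RR^N$ is \emph{$\eta$-Gaussian} if its law is within Wasserstein-1 distance $\eta$ of the law of $\ba\bg$, for some $\ba\ge0$ independent of $\bg$ with $\EE\ba^2\le1$.
\end{definition}

\begin{proposition}\label{prop:L}
Fix $k\ge2$ and $\eta>0$. There are $\delta>0$, an integer $B$, and a polynomial-time map from 3-CNF formulas to matrices $L\succeq0$ of size $N\times N$, together with a partition of $[N]$ into blocks of size $k$. We have $L\one=\one$, the matrix $BL$ has integer entries and absolute row sums at most $B^2$, and:
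\begin{enumerate}
\item[(i)] If the formula is satisfiable, some $k$-coloring $x$ has $Lx=0$ and uses each color once in each block.
\item[(ii)] Otherwise, every $f\in\RR^N$ with $\|f\|\le1$ and $\la f,Lf\ra\le\delta$ is $\eta$-Gaussian.
\end{enumerate}
\end{proposition}

We start from smooth label cover \cite{Kho02}, in the form given in \cite{GRSW16} (see also \cite{BRS17}). An instance is a regular graph $(V,E)$ with a map $\pi_{ev}:[R]\to[R']$ for each edge $e$ and endpoint $v$. A labeling $\ell:V\to[R]$ satisfies $e=uv$ if $\pi_{eu}(\ell(u))=\pi_{ev}(\ell(v))$. For every $\zeta>0$ there is a $t$ such that, for every $\sigma>0$, it is NP-hard to distinguish satisfiable instances from those where no labeling satisfies a $\zeta$ fraction of the edges. This holds for instances with the following properties.
\begin{itemize}
\item Each $\pi_{ev}$ is at most $t$-to-one.
\item For each $v$ and $i\ne i'$, at most a $\sigma$ fraction of the edges $e\ni v$ have $\pi_{ev}(i)=\pi_{ev}(i')$.
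\item Any $\theta|V|$ vertices span at least $\theta^2|E|/2$ edges.
\end{itemize}
The construction is a repetition of bounded-occurrence 3-SAT, so $R$, $R'$ and the degree depend only on $\zeta$ and $\sigma$.

\begin{proof}[Proof of Proposition~\ref{prop:L}]
The index set is $V\times\mathbb Z_k^R$, and the blocks are the sets $\{(v,z+c\one):c\in\mathbb Z_k\}$. Given $f$, write $f_v=f(v,\cdot)$. Let $f_v^{=1}(z)=\sum_i f_{v,i}(z_i)$ be its orthogonal projection onto sums of mean-zero functions of single coordinates. Define $L$ by
\[
\la f,Lf\ra=\EE_v\|f_v-f_v^{=1}\|^2+\EE_{e=uv}\sum_{j\in[R']}\Big\|\sum_{i\in\pi_{eu}^{-1}(j)}f_{u,i}-\sum_{i\in\pi_{ev}^{-1}(j)}f_{v,i}\Big\|^2 .
\]
Constants have no linear part, so $L\one=\one$. Each row has boundedly many nonzero entries, with bounded numerators and denominators, which gives $B$. If $\ell$ satisfies all edges, then $x(v,z)=s_{z_{\ell(v)}}$ proves (i).

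Now let $f$ be as in (ii), and let $\theta>0$ be small. Call $v$ \emph{influential} if $\|f_v\|\le1/\theta$ and $\max_i\|f_{v,i}\|\ge\theta$. We claim that fewer than $\theta|V|$ vertices are influential, for suitable $\zeta,\sigma,\delta$. Suppose otherwise. For influential $v$, the set $I_v=\{i:\|f_{v,i}\|\ge\theta/4t\}$ has size at most $16t^2/\theta^4$. Among the edges joining two influential vertices, discard those for which some $\pi_{ev}$ is not injective on $I_v$. Also discard those whose term in $\la f,Lf\ra$ is at least $\theta^2/16$. For small enough $\sigma$ and $\delta$, at least $\theta^2|E|/4$ edges remain.

Take a remaining edge $e=uv$, an index $i$ with $\|f_{u,i}\|\ge\theta$, and $j=\pi_{eu}(i)$. The sum over $\pi_{eu}^{-1}(j)$ has norm at least $3\theta/4$, so the sum over $\pi_{ev}^{-1}(j)$ has norm at least $\theta/2$. At most one index of the latter sum lies in $I_v$, so one of its terms has norm at least $\theta/4$. Label each influential $v$ by a uniform element of $\{i:\|f_{v,i}\|\ge\theta/4\}$, a set of size at most $16/\theta^4$. In expectation this satisfies at least a $\theta^{10}/1024$ fraction of the edges. Choosing $\zeta$ smaller than this, and then $t$, $\sigma$, $\delta$ in that order, proves the claim.

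Call $v$ \emph{exceptional} if it is influential or $\|f_v\|>1/\theta$. At most a $2\theta$ fraction of the vertices are exceptional, and they contribute at most $\sqrt{2\theta}$ to the average of $|f|$. Set $a_v=0$ for these vertices and $a_v=\|f_v^{=1}\|$ for the others. For non-exceptional $v$, the function $f_v^{=1}$ is a sum of independent centered terms bounded by $\sqrt k\theta$. By the central limit theorem in Wasserstein distance, its law is within $O(\sqrt k\theta)$ of $\mathcal N(0,a_v^2)$. Hence $f$ is $O(\sqrt\delta+\sqrt\theta+\sqrt k\theta)$-Gaussian, with $\ba=a_v$ for uniform $v$.
\end{proof}

\section{Random Lifts}\label{sec:lifts}

Let $H$ be a $d$-regular multigraph on $N$ vertices, with $d\ge 3$ and $N\to\infty$. Its \emph{random $m$-lift} has $n=Nm$ vertices, arranged in $N$ \emph{fibers} of size $m$. Each edge of $H$ is replaced by an independent uniform bijection between the corresponding fibers; a loop is replaced by a permutation of its fiber. Let $\bA$ be the adjacency matrix of the lift. Any coloring of $H$ pulls back to a coloring of the lift with the same value.

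For a coloring $x$ of the lift, its \emph{profile} $f$ records the average of $x$ on each fiber. We regard $f$ as a function on $H$ or on the lift, and we put $r=x-f$. Since $\bA$ preserves the functions that are constant on fibers,
\begin{equation}\label{eq:split}
\la x,\bA x\ra=\la f,A_Hf\ra+\la r,\bA r\ra .
\end{equation}

\subsection{Spectrum and Girth}

\begin{lemma}\label{lem:spec}
For every $\eps>0$ there is a $C$ such that the following holds w.h.p.\ whenever $m\ge(Nd)^C$. One can change at most $\sqrt n$ edges of the random $m$-lift, in polynomial time, to obtain a simple $d$-regular graph $G$ of girth at least $1/\eps$. Let $I$ be the smallest interval containing $\pm2\sqrt{d-1}$ and the nontrivial eigenvalues of $H$. Then the nontrivial eigenvalues of the lift and of $G$ are within $\eps\sqrt d$ of $I$.
\end{lemma}

\noindent The removal of short cycles is similar to that in \cite{Par21}.

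\begin{proof}
We use the effective strong convergence theorem of Chen, Garza-Vargas, Tropp, and van Handel \cite{CGTH24}. Consider a self-adjoint linear polynomial with $N\times N$ matrix coefficients in $M\ge2$ independent uniform $m\times m$ permutation matrices and their inverses, restricted to $\RR^N\otimes\one^\perp$. Suppose its norm is at most $K$ under every unitary substitution. Then its norm exceeds its norm in the regular representation of the free group by $\eps'<K$ with probability at most $(2K\log(2M)/\eps')^{O(1)}N/m$.

The restriction of $\bA$ to functions with zero profile is such a polynomial, with $M=Nd/2$ and $K=d$. In the regular representation it is the adjacency operator of a union of $d$-regular trees, which has norm $2\sqrt{d-1}$. So w.h.p.\ the nontrivial eigenvalues of the lift are within $\eps\sqrt d/2$ of $I$.

Fix a large integer $\rho\ge1/\eps$, and call a cycle \emph{short} if it has length at most $\ell=50\rho$. Loops and double edges count as cycles. A fixed connected multigraph with $v$ vertices and $e$ edges appears $O(Nd^em^{v-e})$ times in the lift in expectation. Hence w.h.p.\ there are at most $N^2d^\ell$ short cycles, and they are at pairwise distance more than $4\ell$.

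Choose an edge $uv$ in each short cycle. Choose a partner edge $u'v'$ at distance more than $4\ell$ from all short cycles and all other partners, and replace $uv,u'v'$ by $uu',vv'$. Call the result $G$. A short cycle of $G$ would use new edges from just one replacement, and it would use both of them. It would then contain a short path from $u'$ to $v'$ in the lift avoiding $u'v'$, which is impossible. So $G$ has girth more than $\ell$.

Let $S$ be the set of endpoints of changed edges, and let $U$ be the set of vertices within distance $\rho+1$ of $S$. Each component of $G[U]$ meets $S$ in at most four vertices, so it has diameter at most $8(\rho+2)$. By the girth bound, $G[U]$ is a forest, so its adjacency matrix has norm at most $2\sqrt{d-1}$.

Put $\phi_u=\frac\pi2\min(1,\mathrm{dist}(u,S)/\rho)$. For a unit vector $y\perp\one$, let $y'=y\cos\phi$ and $y''=y\sin\phi$, so that $\|y'\|^2+\|y''\|^2=1$. Then
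\[
\la y,A_Gy\ra-\la y',A_Gy'\ra-\la y'',A_Gy''\ra=\frac1n\sum_{u,v}(A_G)_{uv}\big(1-\cos(\phi_u-\phi_v)\big)y_uy_v=O(\sqrt d/\rho^2),
\]
because only edges of $G[U]$ contribute. The vector $y'$ is supported on the forest. The vector $y''$ vanishes on $S$, so $\la y'',A_Gy''\ra=\la y'',\bA y''\ra$. Its component along $\one$ has squared norm at most $|U|/n=o(1/d)$. Hence $\la y,A_Gy\ra$ is within $\eps\sqrt d$ of $I$ when $\rho$ is large.
\end{proof}

Changing $\sqrt n$ edges alters $\val_k$, $\bis$, and the independence ratio by $o(1)$. From now on we therefore analyze the lift itself.

\subsection{Comparison with the Gaussian Model}

The next lemma says that the second term of \eqref{eq:split} behaves like a GOE quadratic form. It is a version for lifts of the universality results of \cite{DMS17,Sen18}. The idea of leaving some endpoints unmatched comes from interpolation with prescribed degrees \cite{Sal16}.

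\begin{lemma}\label{lem:gauss}
Fix $k$, $C_0$, and $\eps>0$. There is a $d_0$ such that the following holds for $d\ge d_0$, where $d$ may grow with $N$. Suppose the nontrivial eigenvalues of $H$ are at most $C_0\sqrt d$ in absolute value, and $m\ge(Nd)^3$. Let $\Sigma$ be any nonempty deterministic set of $k$-colorings of the vertices of the lift. Then for either choice of sign, w.h.p.,
\[
\left|\max_{x\in\Sigma}\frac{\pm\la x,\bA x\ra}{\sqrt d}-\EE\max_{x\in\Sigma}\Big[\frac{\pm\la f,A_Hf\ra}{\sqrt d}+\la r,\bW r\ra\Big]\right|\le\eps .
\]
\end{lemma}

\begin{proof}
Fix a small $\delta>0$ and a large $\beta$, and let $T=(1-\delta)nd/2$. We build the lift gradually. Each of the two ends of an edge of $H$ has a \emph{pool}, which is initially the whole fiber. At the arrivals of a rate-one Poisson process, choose a uniform edge of $H$, remove a uniform vertex from each of its two pools, and join these vertices. If the pools are empty, do nothing. After time $T$, complete every bijection uniformly. The result is the random lift.

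\emph{Pools are representative.} Fix a time $t\le T$. Given their sizes, the $d$ pools $U_1,\dots,U_d$ in a fiber are independent uniform subsets. Put $p_j=m\one_{U_j}/|U_j|-1$, a function on the fiber. By Chernoff bounds, with probability $1-Nd^2e^{-\Omega(\delta^4m/d^2)}$ the following hold in all fibers: $|U_j|\ge\delta m/2$, and $|\la p_i,p_j\ra|\le1/d$ for $i\ne j$. The Gram matrix of the $p_j$ then has norm at most $3/\delta$. Consequently, for \emph{every} vector-valued $\psi$ on the fiber with $|\psi_u|\le4$,
\begin{equation}\label{eq:bessel}
\frac1d\sum_{j}\big|\text{mean of $\psi$ on $U_j$}-\text{mean of $\psi$ on the fiber}\big|^2\le\frac{48}{\delta d}.
\end{equation}

Let $uv$ be the next edge to be added. Since $r$ has mean zero on each fiber, \eqref{eq:bessel} and Cauchy--Schwarz give
\begin{equation}\label{eq:first}
\EE_{uv}[r_u\cdot r_v]=O\big(1/(\delta d)\big).
\end{equation}
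For general $\psi$ on the lift with $|\psi_u|\le4$ and overall mean $\bar\psi$, first replace pool means by fiber means, and then use the eigenvalue bound for $H$. This gives
\begin{equation}\label{eq:second}
\EE_{uv}[\psi_u\cdot\psi_v]=|\bar\psi|^2+O\big((\delta^{-1/2}+C_0)/\sqrt d\big).
\end{equation}

\emph{Interpolation.} Let $E_t$ be the set of edges present at time $t$, and let $\bg_{uv}$ be independent standard Gaussians indexed by ordered pairs. Define
\[
\mathcal H_t(x)=\frac{\pm n\la f,A_Hf\ra}{\sqrt d}\pm\frac2{\sqrt d}\sum_{uv\in E_t}r_u\cdot r_v+\frac{2\sqrt{T-t}}{n\sqrt d}\sum_{u,v}\bg_{uv}\,r_u\cdot r_v
\]
and $F(t)=\EE\log\sum_{x\in\Sigma}e^{\beta\mathcal H_t(x)}$. Put $b=2\beta/\sqrt d$. Write $[\,\cdot\,]_t$ for the average over independent samples $x,x'$ from the Gibbs measure, with residuals $r,r'$. Differentiating the Poisson part and integrating the Gaussian part by parts,
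\[
F'(t)=\EE\log\big[e^{\pm b\,r_u\cdot r_v}\big]_t-\frac{b^2}2\,\EE\Big[\,|\overline{r\otimes r}|^2-|\overline{r\otimes r'}|^2\Big]_t .
\]
The logarithm equals
\[
\pm b[r_u\cdot r_v]_t+\frac{b^2}2\big[(r_u\cdot r_v)^2-(r_u\cdot r_v)(r'_u\cdot r'_v)\big]_t+O(b^3).
\]
Apply \eqref{eq:first} to the first term. Apply \eqref{eq:second} to the second, with $\psi=r\otimes r$ and $\psi=r\otimes r'$. The main terms cancel, and the event that \eqref{eq:bessel} fails is negligible. We get $F'(t)=O_{\beta,\delta,C_0}(d^{-3/2})$, so $|F(T)-F(0)|=O_{\beta,\delta,C_0}(n/\sqrt d)$. Therefore
\[
\frac1n\Big|\EE\max_\Sigma\mathcal H_T-\EE\max_\Sigma\mathcal H_0\Big|\le\frac{\log k}\beta+O_{\beta,\delta,C_0}(d^{-1/2}).
\]
The Gaussian term of $\mathcal H_0/n$ is distributed as $\sqrt{1-\delta}\,\la r,\bW r\ra$. Removing the factor $\sqrt{1-\delta}$ changes the expected maximum by $O(\delta)$.

\emph{The remaining edges.} At time $T$ all pools have size at most $2\delta m$, except with negligible probability. For fixed $x$, consider the sum of $r_u\cdot r_v$ over the edges added later. By \eqref{eq:bessel} its conditional mean is $O(n)$. By Azuma's inequality for random bijections, it deviates from its mean by $s$ with probability at most $2e^{-\Omega(s^2/(\delta nd))}$. A union bound over the $k^n$ colorings shows that these edges change the normalized expected maximum by $O(\sqrt{\delta\log k}+d^{-1/2})$.

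By \eqref{eq:split}, choosing $\delta$, $\beta$, and then $d_0$ proves the claim in expectation. A transposition in one bijection changes the maximum by $O(1/(n\sqrt d))$, so Azuma's inequality also gives concentration.
\end{proof}

\begin{corollary}\label{cor:lower}
In the setting of Lemma~\ref{lem:gauss}, with $m$ divisible by $2k$, the lift w.h.p.\ has $\val_k\ge P_k-2\eps$ and $\bis\ge P_2-2\eps$.
\end{corollary}

\begin{proof}
By permutation symmetry, a maximizer of $\la x,\bW x\ra$ over balanced colorings, with ties broken at random, is a uniformly random balanced coloring. Its profile satisfies $\EE\|f\|^2=O(1/m)$. So the expectation in Lemma~\ref{lem:gauss} is at least $P_k-o(1)$.
\end{proof}

\section{Planting at the Edge of the Spectrum}

\subsection{Gaussian Eigenvectors Do Not Raise the Ground State}

\begin{proposition}\label{prop:edge}
For every $\eps>0$ there is an $\eta>0$ with the following property. Let $y\in\RR^n$ be $\eta$-Gaussian with $\|y\|=1$, and let $q\in[0,1]$. Let $\Sigma\subseteq\{\pm1\}^n$ be a nonempty set on which $\la x,y\ra=\sqrt q$. Then
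\[
2q+\EE\max_{x\in\Sigma}\big\la x-\sqrt q\,y,\ \bW(x-\sqrt q\,y)\big\ra\le P_2+\eps .
\]
\end{proposition}

The term $2q$ is the energy that $x$ collects from $y$ when $y$ is an eigenvector with eigenvalue $2$.

We recall two facts about spin glasses. Let $\beta>0$, and let $\gamma:[0,1]\to[0,\beta]$ be a nondecreasing step function. Let $\Phi(t,z)$ solve the Parisi equation
\begin{equation}\label{eq:pde}
\partial_t\Phi+2\big(\Phi''+\gamma(t)(\Phi')^2\big)=0,\qquad\Phi(1,z)=\beta^{-1}\log(2\cosh\beta z),
\end{equation}
where primes denote derivatives in $z$. The solution is even, convex, and $1$-Lipschitz in $z$, and its $z$-derivatives are bounded. The \emph{Parisi formula} \cite{Tal06} identifies the limiting free energy of the SK model with the infimum over $\gamma$ of
\[
\mathcal P(\beta,\gamma)=\Phi(0,0)-2\int_0^1t\gamma(t)\,dt .
\]
In particular, $\inf_\gamma\mathcal P(\beta,\gamma)\le P_2+\beta^{-1}\log2$.

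The second fact is \emph{Guerra's bound} \cite{Gue03}, started at overlap $q$. Let $\mathcal H$ be a centered Gaussian process on $\Sigma\subseteq\{\pm1\}^n$ with covariance $n\xi(\la x,x'\ra)$, where $\xi(t)=2(t-q)^2$. Then for every $w\in\RR^n$,
\begin{equation}\label{eq:guerra}
\EE\max_{x\in\Sigma}\Big[\frac{\mathcal H(x)}n+\la w,x\ra\Big]\le\frac1n\sum_u\Phi(q,w_u)-2\int_q^1t\gamma(t)\,dt .
\end{equation}
The usual proof \cite[Chapter 3]{Pan13} applies, with a cascade whose overlaps $t_{\alpha\alpha'}$ lie in $[q,1]$. The derivative along the interpolation is a negative multiple of the average of $(\la x,x'\ra-t_{\alpha\alpha'})^2$. At the decoupled end of the interpolation one enlarges $\Sigma$ to the whole cube. Bounds on such bands underlie the generalized TAP free energy of \cite{CPS23}.

\begin{proof}[Proof of Proposition~\ref{prop:edge}]
Fix $\beta$ and $\gamma$ with $\mathcal P(\beta,\gamma)\le P_2+\eps/2$. On $\Sigma$ we have $\la x-\sqrt qy,x'-\sqrt qy\ra=\la x,x'\ra-q$. So $n$ times the quadratic form in the statement has covariance $n\xi(\la x,x'\ra)$. Let $\Lambda$ denote the left side of the claim. For any $h\ge0$, applying \eqref{eq:guerra} with $w=hy$ gives
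\begin{equation}\label{eq:lambda}
\Lambda\le2q-h\sqrt q+\EE\,\Phi(q,h\ba\bg)+h\eta-2\int_q^1t\gamma(t)\,dt .
\end{equation}

\emph{A mixture is no better than one Gaussian.} We use the known fact that $\Phi''(t,z)$ is nonincreasing in $|z|$, and include its proof. The function $\omega=\Phi'''$ is bounded and odd. Differentiating \eqref{eq:pde} three times gives
\[
\partial_t\omega+2\omega''+4\gamma\Phi'\omega'+12\gamma\Phi''\omega=0 .
\]
This equation is linear in $\omega$, with bounded coefficients. We have $\omega(t,0)=0$, and $\omega(1,z)\le0$ for $z\ge0$ because $\tanh$ is concave there. The maximum principle gives $\omega\le0$ on $z\ge0$.

The derivative of $v\mapsto\EE\,\Phi(q,\sqrt v\bg)$ is $\frac12\EE\,\Phi''(q,\sqrt v\bg)$, which is therefore nonnegative and nonincreasing. So this function is concave and nondecreasing. Since $\EE\ba^2\le1$, Jensen's inequality gives
\begin{equation}\label{eq:jensen}
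\EE\,\Phi(q,h\ba\bg)\le\EE\,\Phi(q,h\bg).
\end{equation}

\emph{One Gaussian gains nothing.} We test the control representation of \cite{AC15} on a linear control. Let $\bm B$ be a Brownian motion, and put
\[
\bm X_t=2\bm B_t+4\int_0^t\gamma(s)\bm B_s\,ds .
\]
By It\^o's formula and \eqref{eq:pde}, the drift of $\Phi(t,\bm X_t)$ is $4\gamma\bm B_t\Phi'-2\gamma(\Phi')^2\le2\gamma\bm B_t^2$. Now choose $h$ to be the standard deviation of the centered Gaussian $\bm X_q$. Then $h\le2+4\beta$, and
\[
\EE\,\Phi(q,h\bg)\le\Phi(0,0)+2\int_0^qt\gamma(t)\,dt,
\qquad
h\sqrt q\ge\EE[\bm X_q\bm B_q]=2q+4\int_0^qt\gamma(t)\,dt .
\]
The second inequality is Cauchy--Schwarz. Substituting these and \eqref{eq:jensen} into \eqref{eq:lambda} yields $\Lambda\le\mathcal P(\beta,\gamma)+(2+4\beta)\eta$. Take $\eta=\eps/(4+8\beta)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:ram}}

It suffices to prove the theorem with errors $O(\eps)$. Take $\eta$ from Proposition~\ref{prop:edge}, and take $L$ from Proposition~\ref{prop:L} with $k=2$. Let $\Pi$ be the orthogonal projection onto $\ker L$. It is computable in polynomial time, and $\Pi\one=0$.

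\emph{The base graph.} Put $d=N^4$, which is even, and $\lambda=\lfloor2\sqrt{d-1}\rfloor-2N$. With $J$ the all-ones matrix, consider
\[
\frac dNJ-\lambda\Pi .
\]
Round its off-diagonal entries to the nearest even integers, symmetrically, and adjust the diagonal so that every row sums to $d$. All entries are nonnegative and even, so the result is the adjacency matrix $A_H$ of a $d$-regular multigraph. The rounding error has absolute row sums at most $2N$, and hence norm at most $2N$. So $H$ is Ramanujan.

Let $m$ be a multiple of $4$ that is a sufficiently large power of $Nd$, and output the graph of Lemma~\ref{lem:spec}. It has the required degree, girth, and spectrum w.h.p.

\emph{Satisfiable case.} There is an $x\in\{\pm1\}^N$ with $\Pi x=x$. So $\val_2\ge(\lambda-2N)/\sqrt d=2-o(1)$.

\emph{Unsatisfiable case.} The lower bound on $\val_2$ is Corollary~\ref{cor:lower}. For the upper bound, note that $-\la f,A_Hf\ra/\sqrt d\le2\|\Pi f\|^2+o(1)$. By Lemma~\ref{lem:gauss}, it suffices to show that
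\begin{equation}\label{eq:goal}
\EE\max_{x\in\{\pm1\}^n}\big[2\|\Pi f\|^2+\la r,\bW r\ra\big]\le P_2+\eps+o(1).
\end{equation}
There are $(m+1)^N=e^{o(n)}$ profiles, and $\la r,\bW r\ra$ has variance at most $2/n$. By Gaussian concentration, it is enough to bound the expected maximum over the set $\Sigma_f$ of colorings with one fixed profile $f$.

Let $Q$ be the projection onto functions with zero profile, so that $r=Q(x-\Pi f)$. The matrix $\bW-Q\bW Q$ is centered and independent of $Q\bW Q$. By Jensen's inequality,
\begin{equation}\label{eq:Q}
\EE\max_{\Sigma_f}\la r,\bW r\ra\le\EE\max_{\Sigma_f}\la x-\Pi f,\bW(x-\Pi f)\ra .
\end{equation}
If $\Pi f=0$, the right side is at most $P_2+o(1)$. Otherwise put $q=\|\Pi f\|^2$ and $y=\Pi f/\sqrt q$. Then $y$ is a unit vector in $\ker L$, so it is $\eta$-Gaussian, and so is its pullback to the lift. Moreover $\la x,y\ra=\la f,y\ra=\sqrt q$ on $\Sigma_f$. Proposition~\ref{prop:edge} now gives \eqref{eq:goal}.

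\emph{Bisection.} Use $\frac dNJ+\lambda\Pi$ instead. The planted vector is balanced. Balanced colorings have $f\perp\one$, so $\la f,A_Hf\ra/\sqrt d\le2\|\Pi f\|^2+o(1)$. The rest of the argument is unchanged.\qed

\begin{remark}[The Gaussian model]
Extend $\Pi$ to $\RR^n$ by zero on the range of $Q$. The matrix $Q\bW Q+2\Pi$ has norm $2+o(1)$, and it differs from $\bW$ by a matrix of rank at most $2N\le n^\eps$. By \eqref{eq:goal}, it is NP-hard to decide whether its quadratic form has maximum at least $2$ or at most $P_2+\eps$ on the cube. This is a worst-case counterpart of the main result of \cite{BKW20}.
\end{remark}

\section{Reductions at Constant Degree}

\subsection{Cuts: Proof of Theorem~\ref{thm:cut}}\label{sec:cut}

The projection $\Pi$ is dense, so we use the sparse matrix $L$ as a penalty instead. Again we allow errors $O(\eps)$.

\emph{Bounded vectors near the kernel are small.} Suppose $f\in[-1,1]^N$ is $\eta$-Gaussian. Then $\EE(|\ba\bg|-1)_+\le\eta$, so $\Pr[\ba\ge s]\le\eta/\EE(s|\bg|-1)_+$ for every $s>0$. Also
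\[
\|f\|^2\le\eta+\EE\min(1,|\ba\bg|)\le\eta+s+\Pr[\ba\ge s].
\]
Choose $s$ and then $\eta$ so that this is at most $\eps/k$. Take $L,\delta,B$ from Proposition~\ref{prop:L}, and let $K\ge1/\delta$ be a multiple of $B$. In the unsatisfiable case, each $f\in[-1,1]^N$ has $\|f\|^2\le\eps/k$ or $K\la f,Lf\ra\ge1$. Summing over the $k-1$ coordinates,
\begin{equation}\label{eq:penalty}
\|f\|^2-K\la f,Lf\ra\le\eps\qquad\text{for every }f:[N]\to\mathrm{conv}\{s_1,\dots,s_k\}.
\end{equation}
Replacing $L$ by $L\oplus L$ preserves \eqref{eq:penalty}, so we may assume that $N$ is even.

\emph{The base graph.} For a matrix $Y$ indexed by blocks, let $Y\otimes J_k$ denote the $N\times N$ matrix whose entries are given by $Y$ on the corresponding pairs of blocks. Because $L$ has bounded integer structure, we can find a symmetric nonnegative integer matrix $O$ on the blocks, with equal and bounded row sums, such that $KL-I+O\otimes J_k$ is entrywise nonnegative. By enlarging its diagonal we may assume $O\succeq0$.

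Let $\lambda$ be the largest even integer with $\lambda\le2\sqrt{d-1}-2k$, and set
\[
A_H=\lambda\,(KL-I+O\otimes J_k)+\big(X+2\lceil2\sqrt d\rceil I\big)\otimes J_k+Z .
\]
Here $X$ is the adjacency matrix of a random regular graph on the blocks, with the largest even degree that keeps the row sums at most $d$. The matrix $Z$ is any regular graph of degree less than $2k$ that brings the row sums to exactly $d$.

By Friedman's theorem, the nontrivial eigenvalues of $X$ are w.h.p.\ at most $3\sqrt d$ in absolute value. The middle term is then positive semidefinite, with norm $O(k\sqrt d)$ on $\one^\perp$. Hence
\begin{equation}\label{eq:psd}
A_H\succeq\lambda(KL-I)-2kI,
\end{equation}
and the nontrivial eigenvalues of $H$ lie in $[-2\sqrt{d-1},C_0\sqrt d]$, where $C_0\ge2$ does not depend on $d$. We output the graph of Lemma~\ref{lem:spec}, applied with parameter $\eps/\sqrt d$ and with $m$ divisible by $2k$.

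\emph{Satisfiable case.} The planted coloring has $Lx=0$ and sums to zero on each block. So $-\la x,A_Hx\ra\ge\lambda-2k$, and $\val_k\ge2-O(k/\sqrt d)$.

\emph{Unsatisfiable case.} The lower bound is Corollary~\ref{cor:lower}. By \eqref{eq:penalty} and \eqref{eq:psd}, every profile satisfies $-\la f,A_Hf\ra/\sqrt d\le2\eps+2k/\sqrt d$.

The eigenvalue bound for the lift gives $-\la x,\bA x\ra/\sqrt d\le3-\sqrt d\,|\bar x|^2$, where $\bar x$ is the mean of $x$. So we need only consider the set $\Sigma$ of colorings with $|\bar x|^2\le3/\sqrt d$. Each of these becomes balanced after recoloring an $O_k(d^{-1/4})$ fraction of the vertices. Arguing as in \eqref{eq:Q},
\[
\EE\max_\Sigma\la r,\bW r\ra\le\EE\max_\Sigma\la x,\bW x\ra\le P_k+O_k(d^{-1/8})+o(1).
\]
Lemma~\ref{lem:gauss} now gives $\val_k\le P_k+O(\eps)$ for large $d$.\qed

\subsection{Colorability: Proof of Theorem~\ref{thm:col}}

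A unique game is a biregular bipartite graph on $V\cup W$ with a permutation $\pi_{vw}$ of $[R]$ on each edge. A labeling $\ell$ satisfies $vw$ if $\pi_{vw}(\ell(w))=\ell(v)$. The Unique Games Conjecture \cite{Kho02b} says that for each $\zeta>0$ there is an $R$ for which it is NP-hard to distinguish games of value at least $1-\zeta$ from games of value at most $\zeta$.

\paragraph{The base graph.}
Let $\Omega=W\times[k]^R$ be the set of \emph{types}, and fix a small rational $\nu>0$. For $v\in V$, let $\mu_v$ be the following distribution on $\Omega^k$.
\begin{enumerate}
\item Choose $z^1,\dots,z^k\in[k]^R$ so that, independently for each $i$, the tuple $(z^1_i,\dots,z^k_i)$ is a uniform permutation of $[k]$.
\item Resample each $z^j_i$ uniformly and independently with probability $\nu$, obtaining $\tilde z^j$.
\item Choose independent uniform neighbors $w_1,\dots,w_k$ of $v$, and output $(w_j,\tilde z^j\circ\pi_{vw_j})_{j\in[k]}$.
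\end{enumerate}
For uniform $v$, each of the $k$ entries is uniform on $\Omega$.

The multigraph $H$ has $M$ vertices of each type, where $M\ge|\Omega|$ is a suitable polynomially bounded integer. So $N=M|\Omega|$. One \emph{round} is defined as follows. Take a list of $N/k$ tuples, divided equally among the $v\in V$, in which the tuples belonging to $v$ have empirical distribution exactly $\mu_v$. Each type occupies $M$ positions in the list. Assign the vertices of that type to these positions by a uniform bijection, and place a clique on each tuple.

Perform $D=\lfloor d/(k-1)\rfloor$ independent rounds. If $j=d-D(k-1)>0$, perform one more round using only the first $j+1$ entries of each tuple, with a list of $N/(j+1)$ tuples. Then $H$ is $d$-regular. Each round is a disjoint union of cliques, so
\[
\lambda_{\min}(A_H)\ge-\lceil d/(k-1)\rceil\ge-2\sqrt{d-1}.
\]
We output the graph of Lemma~\ref{lem:spec}, applied with parameter $\eps/\sqrt d$. Note that $D\ge3k$ for large $d$.

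\paragraph{Completeness.}
Given a labeling of value $1-\zeta$, color the vertices of type $(w,z)$ with $z_{\ell(w)}$. At most a $2\zeta+2\nu$ fraction of the edges are monochromatic, and we take this to be less than $\eps$.

\paragraph{Soundness.}
Let $\mathsf h$ be the binary entropy function. Given $p:\Omega\to[0,1]$, sample a tuple from $\mu_v$ and mark each entry independently with probability $p(\text{its type})$. Let $\bm K$ be the number of marked entries, and define
\[
\delta_v=\EE\bm K/k,\qquad\psi_v=-\log\EE\,e^{-\binom{\bm K}2},\qquad\delta_*=14\log k/k^2 .
\]

\begin{lemma}\label{lem:clique}
Let $k$ be large, and suppose the game has value at most a sufficiently small $\zeta=\zeta(k,\nu)$. Then every $p$ with mean at least $2\delta_*$ satisfies $\EE_v[3\psi_v-\mathsf h(\delta_v)]\ge\frac14\delta_*\log k$.
\end{lemma}

\begin{proof}
Let $T_{1-\nu}$ be the resampling operator of step 2, and put $g_v(z)=\EE_w(T_{1-\nu}p(w,\cdot))(z\circ\pi_{vw})$. Given $z^1,\dots,z^k$, the marks are independent with probabilities $g_v(z^j)$. Call $v$ \emph{good} if all influences of $g_v$ are at most $\tau$, for a constant $\tau=\tau(k)$ chosen below.

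At most a $4\zeta/(\tau^2\nu)$ fraction of the vertices are not good, by the usual decoding \cite{KKMO07}. Indeed, label such a $v$ by a coordinate of influence more than $\tau$. By convexity, the matching coordinate has influence at least $\tau/2$ in $T_{1-\nu}p(w,\cdot)$ for at least a $\tau/2$ fraction of the neighbors $w$. Each $w$ has at most $2/(\tau\nu)$ such coordinates, and we label it by a random one.

Since $\EE_v\delta_v\ge2\delta_*$ and $\zeta$ is small, it suffices to show that every good $v$ satisfies
\begin{equation}\label{eq:linear}
3\psi_v-\mathsf h(\delta_v)\ge\tfrac12(\delta_v-\delta_*)\log k .
\end{equation}
This is immediate if $\delta_v<k^{-3}$.

Suppose $\delta_v\ge k^{-1/2}$. The Markov operator from $z^1$ to $z^2$ has eigenvalues $(-1/(k-1))^i$. So two marks have covariance at most $\delta_v/(k-1)^2$, and $\mathrm{Var}\,\bm K\le2k\delta_v$. Chebyshev's inequality gives $\EE\, e^{-\binom{\bm K}2}\le9/\sqrt k$. Thus $3\psi_v\ge\log k$, and \eqref{eq:linear} follows.

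Finally suppose $k^{-3}\le\delta_v<k^{-1/2}$. Scale $g_v$ down to a function $g$ of mean $\delta=\min(\delta_v,1/k)$. This can only decrease $\psi_v$ and the influences. We use Mossel's theorem \cite{Mos10}. Consider two $[0,1]$-valued functions on a power of a fixed finite correlated space with maximal correlation $\rho<1$, and suppose their influences are at most $\tau$. Then, up to an error that vanishes as $\tau\to0$, the expectation of their product lies between the Gaussian quadrant probabilities with the same marginals and correlations $-\rho$ and $\rho$.

For $\rho\le3/k$ and marginals in $[k^{-7},\frac12]$, both quadrant probabilities are $1+o(1)$ times the product of the marginals as $k\to\infty$, because the thresholds are $O(\sqrt{\log k})$. The maximal correlation of $z^1_i$ with $z^2_i$ is at most $3/k$, and so is that of $(z^1_i,z^2_i)$ with $z^3_i$. The function $g(z^1)g(z^2)$ has influences at most $4\tau$. For small $\tau$, two applications of the theorem give
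\[
\EE\,g(z^1)g(z^2)=(1+o(1))\delta^2,\qquad\EE\,g(z^1)g(z^2)g(z^3)=(1+o(1))\delta^3 .
\]
Hence $\Pr[\bm K\ge2]\ge\EE\binom{\bm K}2-2\EE\binom{\bm K}3\ge k^2\delta^2/7$, and so $3\psi_v\ge\frac14\min(1,k^2\delta_v^2)$.

For $\delta_v\ge1/k$ this implies \eqref{eq:linear}, since its other terms tend to zero as $k\to\infty$. For $\delta_v<1/k$, use $\mathsf h(s)\le2s\log k+k^{-2}$ together with $\frac14k^2s^2-\frac52s\log k\ge-\frac{25}4(\log k)^2/k^2$.
\end{proof}

We first apply a first moment bound to $H$. Let $e(S)$ be the number of edges of $H$ inside $S$, and put
\[
\mathcal Z=\sum_{|S|\ge2\delta_*N}e^{-e(S)} .
\]
Fix a set $S$ that contains a fraction $p(\omega)$ of the vertices of each type $\omega$. In one round, the positions occupied by $S$ are distributed as independent marks, conditioned on an event of probability at least $(M+1)^{-|\Omega|}=e^{-o(N)}$. By Jensen's inequality over the tuples belonging to each $v$,
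\[
\EE\,e^{-e(S)}\le\exp\Big(-\frac{DN}k\,\EE_v\psi_v+o(N)\Big).
\]
By concavity of $\mathsf h$, at most $\exp(N\,\EE_v\mathsf h(\delta_v))$ sets $S$ correspond to a given $p$. There are $e^{o(N)}$ choices of $p$. Lemma~\ref{lem:clique} and Markov's inequality show that $\mathcal Z\le e^{-\Omega(N)}$ w.h.p. Fix such an $H$.

We now apply a first moment bound to the lift. The expected number of its independent sets that occupy a fraction $f_a$ of each fiber $a$ is at most $e^{m\Psi(f)}$, where
\[
\Psi(f)=\sum_a\mathsf h(f_a)-\sum_{ab\in E(H)}f_af_b .
\]
Since $(m+1)^Ne^{-m}=o(1)$, w.h.p.\ every independent set of the lift has $\Psi(f)\ge-1$.

Suppose one of them has density at least $3\delta_*$. Let $\bm S$ contain each vertex $a$ of $H$ independently with probability $f_a$. Then $\Psi(f)$ is the entropy of $\bm S$ minus $\EE\,e(\bm S)$. The event $|\bm S|\ge2\delta_*N$ has probability $1-o(1)$, so conditioning on it changes both terms by $o(N)$. The Gibbs variational principle gives $\log\mathcal Z\ge\Psi(f)-o(N)\ge-o(N)$, a contradiction. Therefore every independent set has density less than $3\delta_*=O(\log d/d)$.\qed

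\end{document}
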